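# Sharp stability for Serrin's problem in arbitrary domains, for all $p$ and all bounded nonlinearities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u>0$ solve $-\Delta_pu=f(u)$ in a bounded open set $\Omega\subset\mathbb R^N$, with $u=0$ on $\partial\Omega$. We prove that the $L^1$ distance from $\Omega$ to a finite union of balls is at most $C\int_{\partial\Omega}\big||\nabla u|^p-1\big|$. The constant depends only on $N$, $p$, and upper bounds for $|f|$ and the diameter. No convexity, regularity or connectedness of $\Omega$ is assumed, and no sign or continuity of $f$. The linear rate is optimal. For $C^{1,\alpha}$ domains we also prove the optimal estimate in Hausdorff distance.

## 1. Introduction

Fix $N\ge2$, $1<p<\infty$ and $M,R_0>0$. Throughout, $\Omega\subset B_{R_0}$ is open, $f$ is a Borel function with $|f|\le M$, and $u\in C(\overline\Omega)\cap W^{1,p}_{\rm loc}(\Omega)$ is a weak solution of
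$$-\Delta_pu=f(u)\ \text{ and }\ u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .$$

Serrin's theorem [Se, We] and its extensions [GL, BH, Br2, CWZ, FZ] say that a domain on whose boundary $|\nabla u|$ is constant is a ball. We normalize the constant to $1$. Since $u\in C^1(\Omega)$, we can define the deficit in any open set by
$$\sigma(t)=\int_{\{u=t\}}\big||\nabla u|^p-1\big|\,d\mathcal H^{N-1},\qquad \delta(u)=\operatorname*{ess\,liminf}_{t\downarrow0}\sigma(t).$$
If $\partial\Omega$ is $C^1$, $u\in C^1(\overline\Omega)$ and $\nabla u\ne0$ on $\partial\Omega$, then
$$\delta(u)=\int_{\partial\Omega}\big||\nabla u|^p-1\big|\,d\mathcal H^{N-1}.$$
If moreover $\epsilon_0:=\||\nabla u|-1\|_{L^\infty(\partial\Omega)}\le\frac12$, then $\delta(u)\le C\epsilon_0$, because the identity $\int_{\partial\Omega}|\nabla u|^{p-1}=\int_\Omega f(u)$ bounds the perimeter.

### Results

**Theorem 1.** There is $C=C(N,p,M,R_0)$ with the following property. For every solution $u$ there are balls $B^1,\dots,B^n$, with $0\le n\le (MR_0/N)^N$ and radii at least $N/(2M)$, such that
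$$\Big\|\mathbf 1_\Omega-\sum_{i=1}^n\mathbf 1_{B^i}\Big\|_{L^1(\mathbb R^N)}\le C\,\delta(u).$$
If $f\equiv1$, all the radii can be taken equal to $N$.

The estimate controls both $|\Omega\,\Delta\bigcup B^i|$ and the overlaps of the balls. Several balls must be allowed, since disjoint unions of balls can have zero deficit.

**Corollary 2.** Suppose also that $|\Omega|\ge V_0>0$ and that $\min_c\|g-c\|_{L^2(\Omega)}\le P_0\|\nabla g\|_{L^2(\Omega)}$ for all Lipschitz $g$ on $\mathbb R^N$. Then some ball $B$ with $|B|=|\Omega|$ satisfies
$$|\Omega\,\Delta B|\le C(N,p,M,R_0,V_0,P_0)\,\delta(u).$$

For convex $\Omega$, the Poincaré inequality holds with $P_0$ depending only on $R_0$.

**Theorem 3.** Suppose that $\Omega$ is connected and of class $C^{1,\alpha}$. Then there are concentric balls $B_{\rho_-}(z)\subset\Omega\subset B_{\rho_+}(z)$ with
$$\rho_+-\rho_-\le C\,\||\nabla u|-1\|_{L^\infty(\partial\Omega)},$$
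where $C$ depends only on $N,p,M,R_0,\alpha$ and the $C^{1,\alpha}$ character of $\Omega$.

The exponent $1$ is optimal in all three statements. Take $f\equiv1$ and the ellipsoid with semiaxes $N+\epsilon,N,\dots,N$. At each boundary point it has an inscribed tangent ball and an enclosing tangent ball, both of radius $N+O(\epsilon)$. By comparison, $|\nabla u|=1+O(\epsilon)$ on the boundary. All three left-hand sides are at least $c\epsilon$.

The constants come from a compactness argument and are not explicit.

### Previous results

*The $p$-Laplacian.* Zhang and Zou [ZZ], whose paper is our starting point, prove $|\Omega\,\Delta B|\le C\epsilon_0^{\alpha/(2\alpha+2)}$. They assume that $f\ge0$ is continuous, that $u\in C^{1,\alpha}(\overline\Omega)$, and that $\Omega$ and the low superlevel sets of $u$ are convex. Their exponent is at most $1/4$, and Corollary 2 raises it to $1$. I have not been able to consult the very recent preprint [X2] on anisotropic $p$-Laplace problems.

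*The case $p=2$ with $f$ locally Lipschitz.* Aftalion, Busca and Reichel [ABR] prove logarithmic stability. Ciraolo, Magnanini and Vespri [CMV] prove Hölder stability, in terms of the Lipschitz seminorm of $\partial_\nu u$, for a class of smooth domains that includes the convex ones. A linear estimate for $C^{2,\alpha}$ domains is stated in the preprint [X0].

*The case $p=2$ with $f$ constant.* Brandolini, Nitsch, Salani and Trombetti [BNST] allow several balls and an $L^1$ deficit, with a small Hölder exponent. Feldman [Fe] bounds $|\Omega\,\Delta B|$ linearly by an $L^2$ deficit, with a constant that depends on the geometry of $\Omega$. Magnanini and Poggesi [MP] bound $\rho_+-\rho_-$ in uniformly smooth domains. Their estimate is linear in the $L^2$ deficit for $N=2$ and weaker for $N\ge3$, and the exponent is halved for an $L^1$ deficit. Gilsbach and Onodera [GO] obtain linear estimates in Hölder norms near a ball.

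To my knowledge, Theorem 1 is new even for $-\Delta u=1$.

### Method

Section 3 proves an inequality for the midpoints of chords of level sets, in which $f$ does not appear. It uses Brock's continuous Steiner symmetrization [Br1] with a nonlinear speed. A different nonlinear speed occurs in [CHVY], and a quantitative dissipation estimate for Brock's flow occurs in [X1]. Our speed produces a truncation estimate of Boccardo–Gallouët type [BG], which is the source of the linear rate.

Sections 4 and 5 use this inequality to find one low level set on which the Cauchy data of $u$ are radial up to $O(\delta)$. Sections 6 and 7 carry the estimate down to $\partial\Omega$, where there may be holes, tentacles and necks. The key is that the running minimum of $u$ along rays is a supersolution for domain variations. A Pohozaev identity then controls the part of $\Omega$ that the rays do not see.

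## 2. Preliminaries

A constant is *structural* if it depends only on $N,p,M,R_0$. The letters $C,c$ denote positive structural constants. We extend $u$ by zero. Comparison with a radial function gives $u\le H$ with $H$ structural. Put
$$p'=\tfrac p{p-1},\qquad F(t)=\int_0^tf,\qquad \mathbf a(\xi)=|\xi|^{p-2}\xi,\qquad T(\xi)=\mathbf a(\xi)\otimes\xi-\tfrac1p|\xi|^pI .$$
Note that $T(\xi)\xi=|\xi|^p\xi/p'$. We use three known facts.

**(F1)** Bounded weak solutions of $-\Delta_ph=g\in L^\infty$ satisfy interior $C^{1,\alpha'}$ estimates for some $\alpha'>0$ [Di, To]. In $C^{1,\alpha}$ domains with zero boundary data, the estimates hold up to the boundary [Li].

**(F2)** $\mathbf a(\nabla u)\in W^{1,2}_{\rm loc}(\Omega)$ [CM]. Hence $u\in W^{2,2}_{\rm loc}$ where $\nabla u\neq0$. Since $T$ is a $C^1$ function of $\mathbf a$ with zero derivative at $0$, the chain rule gives
$$\operatorname{div}\big(T(\nabla u)+F(u)I\big)=0\quad\text{in }\Omega. \tag{2.1}$$

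**(F3)** (Lipschitz truncation [EG, §6.6].) For $g\in W^{1,1}(\mathbb R^N)$ and $\lambda>0$ there is $\tilde g$ with $\operatorname{Lip}\tilde g\le C_N\lambda$ and $|\{\tilde g\ne g\}|\le C_N\lambda^{-1}\int_{\{|\nabla g|>\lambda\}}|\nabla g|$.

Let $\eta_\epsilon$ be $0$ on $(-\infty,\epsilon]$, $1$ on $[2\epsilon,\infty)$, and affine in between. Call $(u,\delta)$ *admissible* if $u$ is a solution that is Lipschitz on $\mathbb R^N$, $\delta>0$, and
$$\limsup_{\epsilon\to0}\int\eta_\epsilon'(u)\,|\nabla u|\,\big||\nabla u|^p-1\big|\,dx=\limsup_{\epsilon\to0}\frac1\epsilon\int_\epsilon^{2\epsilon}\sigma\le\delta. \tag{2.2}$$

It suffices to prove Theorem 1 for admissible pairs, with $\delta$ in place of $\delta(u)$. Indeed, choose Lebesgue points $\gamma_j\downarrow0$ of $\sigma$ with $\sigma(\gamma_j)\to\delta(u)$. The pairs $((u-\gamma_j)_+,\sigma(\gamma_j)+1/j)$ are admissible, with nonlinearities $f(\cdot+\gamma_j)$. Apply the theorem to them and pass to a subsequential limit, discarding any balls that escape to infinity. From now on $(u,\delta)$ is admissible.

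**Lemma 2.1.** There is a structural $L_0$ such that $\int_{\{|\nabla u|>L_0\}}|\nabla u|^{p+1}\le C\delta$. Consequently, for every measurable set $Z$,
$$\int_Z(1+|\nabla u|)^{p+1}\le C(|Z|+\delta). \tag{2.3}$$

*Proof.* We use a $P$-function, in the tradition of [We]. Where $\nabla u\ne0$, write
$$\mathbf a=\mathbf a(\nabla u),\quad \mathbf n=\frac{\nabla u}{|\nabla u|},\quad A=|\nabla u|^{p-2}\big(I+(p-2)\mathbf n\otimes \mathbf n\big),\quad S=A^{1/2}D^2u\,A^{1/2},$$
$$P=\tfrac1{p'}|\nabla u|^p+F(u)+\tfrac12u^2+MH .$$
With $f=f(u)$, we have $\operatorname{tr}S=-f$, $p'P\ge|\nabla u|^p$, and $A\nabla P=(p-1)[(D\mathbf a)\mathbf a+(f+u)\mathbf a]$.

The identity $\operatorname{div}[(D\mathbf a)\mathbf a-(\operatorname{div}\mathbf a)\mathbf a]=\operatorname{tr}((D\mathbf a)^2)-(\operatorname{div}\mathbf a)^2$ holds in distributions for $W^{1,2}$ fields. Therefore
$$\operatorname{div}(A\nabla P)=(p-1)\big(|S|^2-f^2+|\nabla u|^p-uf\big).$$
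Direct computation also gives
$$A\nabla P\cdot\nabla P=(p-1)|\nabla u|^p\,|S\mathbf n+(f+u)\mathbf n|^2 .$$
The trace-free part of $S$ has operator norm at most $\sqrt{1-1/N}\,|S|$, so $|S\mathbf n+(f+u)\mathbf n|^2\le|S|^2+C$. Hence
$$\operatorname{div}(A\nabla P^{1/p})\ge\tfrac1{p'}P^{-1/p'}\big(|\nabla u|^p-C\big).$$

For a large structural $K_0$, the function $g=(P^{1/p}-K_0)_+$ thus satisfies $\operatorname{div}(A\nabla g)\ge0$ in $\Omega$. On its support we may assume $|\nabla u|^p\ge2+2MH$, and there $g\le C|\nabla u|$.

Test with $\Gamma(u)$, where $\Gamma(t)=\int_0^t\eta_\epsilon(z)(H-z)\,dz$. Since $A\nabla u=(p-1)\mathbf a$, we get $\int\Gamma'(u)\,\mathbf a\cdot\nabla g\le0$. Integrating by parts,
$$\int g\,\eta_\epsilon(u)\big(|\nabla u|^p+(H-u)f\big)\le H\int g\,\eta_\epsilon'(u)|\nabla u|^p\le C\int\eta_\epsilon'(u)|\nabla u|\,\big||\nabla u|^p-1\big| .$$
By (2.2), $\int g|\nabla u|^p\le C\delta$. Finally, $g\ge c|\nabla u|$ where $|\nabla u|$ is large. ∎

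The next lemma is the argument of [BG].

**Lemma 2.2.** On a measure space of total mass $\mu<\infty$, suppose that $\|m\|_{L^{N/(N-1)}}\le Y$ and $\int_{\{|m|\le h\}}g^2\le\Lambda h$ for all $h>0$. Then $\int|g|\le C_N(\Lambda Y)^{1/2}\mu^{1/(2N)}$.

*Proof.* Let $q=N/(N-1)$. A dyadic decomposition gives $\int g^2(h+|m|)^{-q}\le C_N\Lambda h^{1-q}$. By Cauchy–Schwarz, $(\int|g|)^2\le C_N\Lambda h^{1-q}(h^q\mu+Y^q)$. Take $h=Y\mu^{-1/q}$. ∎

## 3. The chord inequality

Fix a unit vector $e$ and write $x=(x',y)$ with $y=x\cdot e$. Let $R_e=I-2e\otimes e$.

Let $v$ be Lipschitz and let $q=(x',t)$ with $t>0$. A *chord* of $v$ over $q$ is a bounded component $(a,b)$ of $\{y:v(x',y)>t\}$ such that, at both endpoints, $v$ is differentiable and $\partial_yv\neq0$. Its midpoint is $m=(a+b)/2$.

The map $\pi_v(x)=(x',v(x))$ has Jacobian $|\partial_yv|$. If $v$ has compact support, the area formula shows that almost every $q$ is *regular*: the fibre $\pi_v^{-1}(q)$ is finite, and at each of its points $v$ is differentiable with $\partial_yv\ne0$.

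To an endpoint with gradient $\xi=(\xi',\xi_N)$ attach the vector $P=(\xi',-1)/|\xi_N|$. Call it $P_-$ at $a$ and $P_+$ at $b$. Implicit differentiation in $q$ gives
$$P_+=Db,\qquad P_-=-Da,\qquad 2Dm=P_+-P_- .$$
In particular, $Dm=0$ if and only if $R_e$ exchanges the two endpoint gradients.

For $P_N<0$ put
$$\hat L(\lambda,P)=\frac{(\lambda^2+|P'|^2)^{p/2}}{p\,|P_N|^{p-1}},\qquad L(P)=\hat L(1,P).$$
At an endpoint, $L(P)=|\xi|^p/(p|\xi_N|)$. The function $\hat L$ is the perspective of $|\cdot|^p/p$, so it is convex and one-homogeneous, and $D^2L>0$. The *dissipation* of a chord is
$$\mathcal D=\big(DL(P_+)-DL(P_-)\big)\cdot(P_+-P_-)\ge0 .$$

**Proposition 3.1.** For every $e$, every $\lambda\in\mathbb R$ and every $h>0$,
$$\int\sum_{\substack{\text{chords of }u\text{ over }q\\ |m-\lambda|\le h}}\mathcal D\;dq\le10\,h\,\delta .$$

*Proof.* Let $\phi(m)=\tanh((m-\lambda)/h)$.

**Step 1: the flow.** Let $E\subset\mathbb R$ be a finite union of disjoint, nondegenerate, compact intervals. Translate each interval with velocity $-\phi(m)$, where $m$ is its current midpoint, and merge intervals when they touch. Call the result at time $s$ the set $E^s$. Then $|E^s|=|E|$ and $E^s\Delta E\subset\partial E+[-s,s]$. We claim that, for $r\ge0$,
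$$E+[-r,r]\subset\tilde E\quad\Longrightarrow\quad E^s+[-r,r]\subset\tilde E^s. \tag{3.1}$$
Suppose an interval lies inside another, with gaps $g_-$ on the left and $g_+$ on the right. Then $\dot g_+=-\dot g_-$ has the sign of $g_--g_+$, since $\phi$ is increasing. So $\min(g_-,g_+)$ does not decrease. Merging does not change the sets, and (3.1) follows.

Now let $v\ge0$ be Lipschitz, compactly supported, and $C^1$ on $\{v>0\}$. For every $x'$ and almost every $t>0$, the set $E(x',t)=\{y:v(x',y)\ge t\}$ is of the above kind. Define
$$v^s(x',y)=\int_0^\infty\mathbf 1_{E(x',t)^s}(y)\,dt .$$
By (3.1), $v^s$ is equimeasurable with $v$, and $v\mapsto v^s$ is a contraction in the supremum norm. With $\ell=\operatorname{Lip}v$ we have
$$E(x',t)+[-r,r]\subset E\big(\tilde x',\,t-\ell(r+|x'-\tilde x'|)\big),$$
so (3.1) also shows that $v^s$ is Lipschitz. For almost every $q$, the chords of $v^s$ are the intervals of $E(q)^s$. Finally,
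$$\min_{|r|\le s}v(x+re)\le v^s(x)\le\max_{|r|\le s}v(x+re). \tag{3.2}$$

**Step 2: the energy.** Let $\mathcal I(v)=\frac1p\int|\nabla v|^p$. We claim that
$$\liminf_{s\downarrow0}\frac{\mathcal I(v)-\mathcal I(v^s)}s\ge\frac12\int\sum_{\text{chords of }v}\phi'(m)\,\mathcal D\,dq. \tag{3.3}$$

Fix $s$. Near a regular value, the initial endpoints are $C^1$ functions of $q$. Partition such a neighbourhood into finitely many sets according to the ordered list of collisions up to time $s$, breaking ties from left to right. Adjacent intervals approach each other with positive speed. By the implicit function theorem, on each set of the partition the collision times and final endpoints are locally restrictions of $C^1$ functions. At almost every point of the set, the derivatives of these final endpoints give the vectors $P_\pm$ of $v^s$. We may therefore follow $P_\pm$ along the flow by the chain rule.

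Between collisions, $\dot P_\pm=\mp\frac12\phi'(m)(P_+-P_-)$. Hence
$$\frac d{ds}\big(L(P_+)+L(P_-)\big)=-\tfrac12\phi'(m)\,\mathcal D. \tag{3.4}$$

Suppose two intervals with velocities $c_1>c_2$ collide at time $s_*(q)$. The merged interval has velocity $c_0\in(c_2,c_1)$. Let $Q_1,Q_2$ be the vectors of the two endpoints that disappear, and put $Q=Q_1+Q_2$. Differentiating the contact condition gives $Ds_*=-Q/(c_1-c_2)$. The vectors of the two surviving endpoints therefore become
$$P_-+\vartheta Q\quad\text{and}\quad P_++(1-\vartheta)Q,\qquad \vartheta=\frac{c_1-c_0}{c_1-c_2}\in(0,1).$$
Subadditivity of $\hat L$ gives
$$L(P+\vartheta Q)\le L(P)+\vartheta\hat L(0,Q)\le L(P)+\vartheta\big(L(Q_1)+L(Q_2)\big).$$
So the sum $\sum L(P)$ over all endpoints does not increase at a collision. The sum $\sum|P_N|$ is conserved throughout the flow.

Assume for the moment that $\partial_yv\ne0$ almost everywhere in $\{v>0\}$. By the area formula,
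$$|\{v^s>0,\ \partial_yv^s\ne0\}|=\int\sum|P_N|\,dq=|\{v>0\}|=|\{v^s>0\}| .$$
So $v^s$ has the same property, and $\mathcal I=\int\sum L(P)\,dq$ for both functions. Hence
$$\mathcal I(v)-\mathcal I(v^s)\ge\int G_s(q)\,dq. \tag{3.5}$$
Here $G_s(q)$ is the decrease of $\sum L(P)$ up to time $s$ if $q$ is regular and all gaps in $E(q)$ exceed $2s$. Otherwise $G_s(q)=0$.

For general $v$, the function $(v-\epsilon\exp y)_+$ has the assumed property for all but countably many $\epsilon>0$. It converges to $v$ uniformly, in $W^{1,p}$, and locally in $C^1$ on $\{v>0\}$. Lower semicontinuity of $\mathcal I$ and Fatou's lemma give (3.5) for $v$. Now (3.4) and Fatou's lemma give (3.3).

**Step 3: the equation.** Take $v=(u-\gamma)_+$, where $\gamma>0$ and $\mathcal H^{N-1}(\{u=\gamma\})<\infty$. For small $s$, the function $v^s-v$ has compact support in $\Omega$. Testing with it and using Young's inequality,
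$$\int f(u)(v^s-v)\le\mathcal I(v^s)-\mathcal I(v)+\frac1{p'}\int\big(|\nabla u|^p-1\big)\big(\mathbf 1_{\{v^s>0\}}-\mathbf 1_{\{v>0\}}\big).$$
We could insert the $-1$ because the two sets have equal measure. By (3.2), their symmetric difference lies in $\{u=\gamma\}+[-s,s]e$. Integrate along lines and use dominated convergence. This bounds the last integral by $2s\,\sigma(\gamma)+o(s)$.

The left side is $o(s)$. Indeed, $\int[F(\gamma+v^s)-F(\gamma+v)]=0$, and the quotient
$$s^{-1}\big[F(\gamma+v^s)-F(\gamma+v)-f(u)(v^s-v)\big]$$
is bounded by (3.2). It tends to zero wherever $u>\gamma$ and $F'(u)=f(u)$. At almost every other point $\nabla v=0$, so $v^s-v=o(s)$ there by (3.2).

Combining this with (3.3) gives $\int_{\{t>\gamma\}}\sum\phi'(m)\mathcal D\,dq\le4\sigma(\gamma)$. By (2.2) we can let $\gamma\to0$ with $\limsup\sigma(\gamma)\le\delta$. Since $\phi'\ge2/(5h)$ on $[\lambda-h,\lambda+h]$, the proposition follows. ∎

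## 4. Sequences with vanishing deficit

Suppose Theorem 1 fails. Then there are admissible pairs $(u_k,\delta_k)$ for which every allowed family of balls has error greater than $k\delta_k$. The empty family shows that $\delta_k\to0$. So it suffices to prove the following.

> For every sequence of admissible pairs with $\delta_k\to0$, there are, along a subsequence, allowed families of balls with error $O(\delta_k)$.

We fix such a sequence, with domains $\Omega_k$ and nonlinearities $f_k$, and pass to subsequences freely. The symbols $\lesssim$ and $O(\cdot)$ denote bounds valid for large $k$, with constants independent of $k$. Unlike $C$, these constants may depend on the sequence and on auxiliary parameters.

**Lemma 4.1.** There is a Lipschitz function $w\ge0$ with the following properties.

(a) $u_k\to w$ in $W^{1,p}(\mathbb R^N)$. There are equi-Lipschitz functions $\tilde u_k\to w$, converging uniformly, with $|\{\tilde u_k\ne u_k\}|\lesssim\delta_k$.

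(b) In $\{w>0\}$, $w$ is $C^1$ and $|\Delta_pw|\le M$.

(c) Let $K\subset\{w>0\}$ be compact and let $\kappa>0$. There are functions $v_k\to w$, converging uniformly, with $\operatorname{Lip}(v_k-w)\le\kappa$ and $|K\cap\{v_k\ne u_k\}|\lesssim\delta_k$.

*Proof.* Lemma 2.1, (F3) and the Arzelà–Ascoli theorem give $\tilde u_k$ and $w$, with $u_k\rightharpoonup w$ in $W^{1,p}$. Testing with $\varphi\,\eta_\epsilon(u_k)$ shows that
$$\int\mathbf a(\nabla u_k)\cdot\nabla\varphi=\int_{\Omega_k}f_k(u_k)\varphi-\int\varphi\,d\mu_k \tag{4.1}$$
for compactly supported continuous $\varphi\in W^{1,p}$. Here $\mu_k\ge0$ is a measure on $\partial\Omega_k$ of mass at most $C$.

Let $\zeta\geq0$ be a smooth cutoff equal to $1$ on $K$, with $w\ge2\vartheta>0$ on its support. Take $\varphi=\zeta(\vartheta-u_k)_+$. For large $k$ it vanishes wherever $u_k=\tilde u_k$, so (2.3) gives $\mu_k(K)\lesssim\delta_k$. As $K$ is arbitrary, $\int w\,d\mu_k\to0$. Now $\varphi=u_k-w$ gives $\int\mathbf a(\nabla u_k)\cdot\nabla(u_k-w)\to0$, which implies strong convergence. This proves (a).

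On a ball $B\Subset\{w>0\}$, solve $-\Delta_ph_k=f_k(u_k)\mathbf 1_{\Omega_k}$ with $h_k=u_k$ on $\partial B$. The $h_k$ are uniformly bounded, so (4.1) gives
$$\int_B\big(\mathbf a(\nabla u_k)-\mathbf a(\nabla h_k)\big)\cdot\nabla(u_k-h_k)=\int_B(h_k-u_k)\,d\mu_k\lesssim\delta_k .$$
By (F1), the $h_k$ are bounded in $C^{1,\alpha'}(\frac12B)$. Hence $|\frac12B\cap\{|\nabla u_k-\nabla h_k|>\lambda\}|\lesssim\delta_k$ for each $\lambda>0$, and $\nabla h_k\to\nabla w$ uniformly on $\frac12B$. This proves (b).

It also shows, with (a), that $\{|\nabla(\zeta(u_k-w))|>\lambda\}$ has measure $O(\delta_k)$ for each $\lambda>0$. Apply (F3) to $\zeta(u_k-w)$ with $\lambda=\kappa/C_N$, use (2.3), and add $w$ to the truncation. This proves (c). ∎

Given $K$ and $\kappa$, let $Z_k$ consist of $\{\tilde u_k\ne u_k\}$ and of those points of $K$ where $(v_k,\nabla v_k)$ and $(u_k,\nabla u_k)$ differ or are undefined. By (2.3),
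$$\int_{Z_k}(1+|\nabla u_k|)^{p+1}\lesssim\delta_k. \tag{4.2}$$

Consider a chord of $w$ over $q_0$ whose closure lies in the interior of $K$. If $\kappa$ is small, $|\partial_yv_k|$ is bounded below near its endpoints. So for large $k$, and for $q$ in a fixed ball $Q$ around $q_0$, the set $\{v_k(x',\cdot)>t\}$ has a unique nearby component. Its endpoints $a_k(q),b_k(q)$, now regarded as points of $\mathbb R^N$, are equi-Lipschitz in $q$. So is $m_k=\frac12(a_k+b_k)\cdot e$.

**Lemma 4.2.** In this situation,
$$\int_Q|Dm_k|+\big|\nabla v_k(b_k)-R_e\nabla v_k(a_k)\big|\,dq\lesssim\delta_k .$$
The choices of $\kappa$, of the radius of $Q$ and of the constant are uniform over any compact family of such chords of $w$, with varying $e$.

*Proof.* By (4.2), the set $Q'=Q\cap(\pi_{u_k}(Z_k)\cup\pi_{v_k}(Z_k))$ has measure $O(\delta_k)$. For $q\in Q\setminus Q'$, the functions $u_k$ and $v_k$ take the value $t$ at the same points of the segment $[a_k,b_k]$, with the same gradients. So the segment is also a chord of $u_k$.

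The vectors $P_\pm$ stay in a fixed compact subset of $\{P_N<0\}$, so $|Dm_k|^2\lesssim\mathcal D$. Let $\lambda$ be the mean of $m_k$ on $Q$. Proposition 3.1 gives
$$\int_{(Q\setminus Q')\cap\{|m_k-\lambda|\le h\}}|Dm_k|^2\lesssim h\,\delta_k\qquad\text{for all }h>0 .$$
Lemma 2.2 and the Sobolev–Poincaré inequality yield
$$\|Dm_k\|_{L^1(Q)}\lesssim\delta_k+\big(\delta_k\|Dm_k\|_{L^1(Q)}\big)^{1/2}.$$
Thus $\|Dm_k\|_{L^1(Q)}\lesssim\delta_k$. The second integrand is $\lesssim|P_+-P_-|=2|Dm_k|$. ∎

Letting $k\to\infty$, we see that every chord $[a,b]$ of $w$, in every direction $e$, satisfies
$$m\text{ is locally constant in }q,\qquad\nabla w(b)=R_e\nabla w(a). \tag{4.3}$$
This is essentially Brock's local symmetry [Br1]. We derive its consequences directly.

**Proposition 4.3.** The set $\{w>0\}$ is a union of $n\le(MR_0/N)^N$ disjoint balls $B_{R_i}(z_i^0)$ with $R_i\ge N/M$. Put $r=|x-z_i^0|$. In the shell $R_i-c<r<R_i$, the function $w$ is radial and $|w'(r)+1|\le C(R_i-r)$. Inside each sphere of this shell, $w$ is larger than on that sphere.

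*Proof.* **Step 1: noncritical points lie on spheres.** Let $w(a)=t>0$ and $\xi=\nabla w(a)\ne0$. For $e\cdot\xi>0$, let $b=a+\ell(e)e$ be the first point of the ray at which $w$ returns to the value $t$.

Choose regular values $(x_j',t_j)\to(a',t)$ with $t_j>w(x_j',b\cdot e)$. The chords over them that start near $a$ converge to $[a,b]$. So (4.3) and continuity give $\nabla w(b)=R_e\xi$. In particular $[a,b]$ is a chord, and $\ell$ is $C^1$ on the hemisphere $\{e\cdot\xi>0\}$.

Differentiating $w(a+\ell(e)e)=t$ in a direction $e'\perp e$ gives $(\xi\cdot e)\,\partial_{e'}\ell=\ell\,\xi\cdot e'$. So $\ell(e)$ is a constant multiple of $\xi\cdot e$, and the segments $(a,b)$ fill a ball $B$. This ball is a component of $\{w>t\}$, and $|\nabla w|$ equals a constant $s_B>0$ on $\partial B$. Call such balls *regular*.

**Step 2: radial continuation.** Every point near $\partial B$ also lies on the boundary of a regular ball. A chord in direction $e$ of a ball with centre $z$ has $m=z\cdot e$. By (4.3), applied in $N$ independent directions, these regular balls are concentric. So $w$ is radial near $\partial B$.

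The maximal annulus around $\partial B$ on which $w$ is radial, positive and has $w'<0$ can therefore end only where $w=0$ or $w'=0$. On this annulus,
$$\big|(r^{N-1}|w'|^{p-1})'\big|\le Mr^{N-1}. \tag{4.4}$$

**Step 3: the boundary condition.** Let $V$ be a smooth vector field. Testing (2.1) with $\eta_\epsilon(u_k)V$ and using (2.2),
$$\int\big(T(\nabla u_k)+F_k(u_k)I\big):DV=\frac1{p'}\int_{\Omega_k}\operatorname{div}V+O(\delta_k).$$
We may assume that $F_k\to F_\infty$ locally uniformly and $\mathbf 1_{\Omega_k}\overset*\rightharpoonup\chi$. By Lemma 4.1(a), $\chi=1$ on $\{w>0\}$ and
$$\int\big(T(\nabla w)+F_\infty(w)I\big):DV=\frac1{p'}\int\chi\operatorname{div}V .$$
In particular, this tensor is divergence free in $\{w>0\}$. Cutting off at a level $t$ gives, for almost every $t>0$,
$$\int_{\{w>t\}}\big(T(\nabla w)+(F_\infty(w)-F_\infty(t))I\big):DV=\frac1{p'}\sum_Bs_B^p\int_{\partial B}V\cdot\nu=\frac1{p'}\int g_t\operatorname{div}V .$$
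The sum is over the regular balls of level $t$, and $g_t=\sum_Bs_B^p\mathbf 1_B$. Every smooth function is a divergence. Hence $g_t\overset*\rightharpoonup\chi$ as $t\to0$ outside a null set.

Fix a ball $B_0\Subset\{w>0\}$. For small $t$ it lies in one component of $\{w>t\}$, so $g_t$ is constant on $B_0$. This constant tends to $1$. Thus $B_0$ lies in regular balls of levels $t\to0$ whose slopes $s_B$ tend to $1$.

By (4.4), for small $t$ the radial annulus continues outward until $w=0$. So the component of $\{w>0\}$ containing $B_0$ is a ball $B_R(z)$, and $w'(R-)=-1$. Going inward, (4.4) gives
$$\big|r^{N-1}|w'(r)|^{p-1}-R^{N-1}\big|\le \tfrac MN(R^N-r^N)$$
until $w'$ vanishes, which happens at the latest at $r=0$. Hence $R\ge N/M$, and the remaining assertions follow. ∎

The case $n=0$ is allowed below, with empty sums.

## 5. An almost radial level set

Fix a small structural $\tau>0$. It will be subject to finitely many smallness conditions, all involving only structural constants. Take $K=\{w\ge\tau\}$. Choose $\kappa\le\tau$ so that Lemma 4.2 applies to all chords of the balls forming $\{w>t\}$, $4\tau\le t\le5\tau$, that subtend an angle of at least $\pi/6$.

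We now drop the index $k$, which is always large. For $t\in[4\tau,5\tau]$, the set $\Sigma_i^t=\{v=t\}\cap B_{R_i}(z_i^0)$ is a uniformly Lipschitz radial graph. It converges uniformly to the corresponding level sphere of $w$. By the definition of $Z$,
$$\{u=t\}\setminus Z=\bigcup_i\Sigma_i^t\setminus Z,\qquad\{u\ge t\}\,\Delta\,\{v\ge t\}\subset Z. \tag{5.1}$$

**Lemma 5.1.** There are $t_*\in[4\tau,5\tau]$, points $z_i\to z_i^0$, and numbers $r_i,s_i$ with $|r_i-(R_i-t_*)|\le C\tau^2$ and $|s_i-1|\le C\tau$, such that the surfaces $\Sigma_i=\Sigma_i^{t_*}$ satisfy
$$\int_{\{u=t_*\}\cap Z}(1+|\nabla u|^p)\,d\mathcal H^{N-1}+\sum_i\mathcal H^{N-1}(\Sigma_i\cap Z)\lesssim\delta, \tag{5.2}$$
$$\int_{\Sigma_i}\big||x-z_i|-r_i\big|+\Big|\nabla v+s_i\frac{x-z_i}{|x-z_i|}\Big|\,d\mathcal H^{N-1}\lesssim\delta. \tag{5.3}$$
Moreover, $t_*$ is a Lebesgue point of $t\mapsto\int_{\{u=t\}}\Phi\,d\mathcal H^{N-1}$ for every continuous $\Phi$.

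*Proof.* Consider pairs $a,b\in\Sigma_i^t$ at angular distance at least $\pi/6$, as seen from $z_i^0$. Parametrize them by $e=(b-a)/|b-a|$ and $x'\in e^\perp$. With $\nu$ the unit normal,
$$d\mathcal H^{N-1}(a)\,d\mathcal H^{N-1}(b)=\frac{|b-a|^{N-1}}{|\nu(a)\cdot e|\,|\nu(b)\cdot e|}\,dx'\,de ,$$
and this factor is bounded. Integrate Lemma 4.2 in $e$. By Chebyshev's inequality, (4.2) and the coarea formula, we can choose $t_*$ with the Lebesgue point property such that (5.2) holds and, for each $i$,
$$\iint|\nabla v(b)-R_e\nabla v(a)|\lesssim\delta ,$$
the integral being over such pairs in $\Sigma_i$.

Fix two opposite poles. Let $\Sigma^\pm\subset\Sigma_i$ be the set of points at angular distance greater than $\pi/4$ from the respective pole. Within angle $\pi/12$ of each pole, choose $a^\pm\in\Sigma_i$ such that $\xi^\pm=\nabla v(a^\pm)$ satisfies
$$\int_{\Sigma^\pm}|\nabla v(b)-R_e\xi^\pm|\,d\mathcal H^{N-1}(b)\lesssim\delta .$$

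For either sign, put $\omega(b)=2\xi\cdot(b-a)/|b-a|^2$. Then
$$R_e\xi=\xi-\omega(b)(b-a),\qquad\nabla\omega(b)=\frac{2R_e\xi}{|b-a|^2}.$$
Since $\nabla v$ is normal to $\Sigma_i$, the tangential gradient of $\omega$ is $O(\delta)$ in $L^1(\Sigma^\pm)$. By the Poincaré inequality, $\omega$ is within $O(\delta)$ of its mean $\omega^\pm$ in $L^1(\Sigma^\pm)$. Proposition 4.3 gives $|\omega^\pm-1/R_i|\le C\tau$.

Put $z^\pm=a^\pm+\xi^\pm/\omega^\pm$. Up to errors that are $O(\delta)$ in $L^1(\Sigma^\pm)$, we now have
$$\nabla v(x)=-\omega^\pm(x-z^\pm),\qquad|\nabla v(x)|=|\xi^\pm| .$$
Comparing on the band $\Sigma^+\cap\Sigma^-$, the two triples $(\omega^\pm,z^\pm,|\xi^\pm|)$ differ by $O(\delta)$. So (5.3) holds with $z_i=z^+$, $s_i=|\xi^+|$ and $r_i=s_i/\omega^+$.

The bound on $s_i$ follows from Proposition 4.3 and $\kappa\le\tau$. The claims about $z_i$ and $r_i$ follow from (5.3) and the uniform convergence of $\Sigma_i$. ∎

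## 6. The boundary layer

Fix $i$, move the origin to $z_i$, and write $R=R_i$. We use polar coordinates $x=r\theta$ with $\theta\in\mathbb S=\mathbb S^{N-1}$, and put $X=x/r$.

By (4.2), choose $r_0\in[R-8\tau,R-7\tau]$ such that
$$\int_{\partial B_{r_0}\cap\{u\le t_*\}}(1+|\nabla u|^p)\,d\mathcal H^{N-1}\lesssim\delta. \tag{6.1}$$
This is possible because $w\ge6\tau$ on these spheres, so the domain of integration lies in $Z$. For $r\ge r_0$ define the *running minimum*
$$U(r\theta)=\min_{r_0\le\varrho\le r}u(\varrho\theta).$$
It is Lipschitz and $U_r\le0$. Almost everywhere on $\{U_r\ne0\}$ we have $U=u$ and $\nabla U=\nabla u$.

**Lemma 6.1.** For every Lipschitz $\zeta\ge0$ with compact support in $\{r\ge r_0,\ U>0\}$,
$$\int_{\{r>r_0\}}T(\nabla U):D(\zeta X)+\zeta f(U)|U_r|\,dx\le C\int_{\partial B_{r_0}}\zeta|\nabla u|^p\,d\mathcal H^{N-1}.$$

*Proof.* Write $U=\min_{0\le\lambda\le1}u\circ\Phi_\lambda$, where $\Phi_\lambda(r\theta)=(r_0+\lambda(r-r_0))\theta$. The radial segments joining $\partial B_{r_0}$ to $\operatorname{supp}\zeta$ lie in a compact subset of $\Omega$. First suppose that $\zeta$ vanishes near $\partial B_{r_0}$.

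Let $G$ be a smooth convex radial function. Put $T_G(\xi)=DG(\xi)\otimes\xi-G(\xi)I$ and $\mathcal Lg=D^2G(\nabla g):D^2g$. For smooth $W$ with $W_r\le0$, integration by parts gives
$$\int T_G(\nabla W):D(\zeta X)=\int\zeta|W_r|\,\mathcal LW .$$

Now let $W$ be the running minimum of a smooth function $g$. It is locally semiconcave, being a minimum of uniformly $C^2$ functions. Use a partition of unity on $\zeta$ and mollify $W$ in polar charts. This preserves $W_r\le0$ and an upper bound on the Hessian. The Hessians converge almost everywhere to the absolutely continuous part of $D^2W$. Almost everywhere on $\{W_r\ne0\}\subset\{W=g\}$, the first and second derivatives of $W$ equal those of $g$. Fatou's lemma therefore gives
$$\int T_G(\nabla W):D(\zeta X)\le\int\zeta|W_r|\,\mathcal Lg. \tag{6.2}$$

Choose $G$ by $G(0)=0$ and $DG(\xi)=\chi(|\xi|/\epsilon)\mathbf a(\xi)$. Here $\chi$ is smooth and nondecreasing, with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. Let $g_j$ be mollifications of $u$, with running minima $W_j$. By (F1) and (F2), $\mathcal Lg_j\to\mathcal Lu$ in $L^1_{\rm loc}(\Omega)$.

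Also $\nabla W_j\to\nabla U$ almost everywhere. Indeed, at a point of differentiability, $\nabla W_j=\nabla(g_j\circ\Phi_\lambda)$ for every minimizing $\lambda$. The same holds for $U$, and limits of minimizers are minimizers. So (6.2) holds with $(g,W)=(u,U)$.

Next,
$$\big|\mathcal Lu+\chi(|\nabla u|/\epsilon)f(u)\big|\le C\,|D(\mathbf a(\nabla u))|\,\mathbf 1_{\{0<|\nabla u|<\epsilon\}},$$
and the right side tends to zero in $L^1_{\rm loc}$ by (F2). Letting $\epsilon\to0$ proves the lemma when $\zeta$ vanishes near $\partial B_{r_0}$.

For general $\zeta$, multiply by $\min\{1,(r-r_0)/\epsilon\}$ and let $\epsilon\to0$. The extra term is bounded as stated, because $|\nabla U|\le\max_\lambda|\nabla u|\circ\Phi_\lambda$ and $\nabla u$ is continuous in $\Omega$. ∎

### The comparison profile

On $[0,t_*]$ solve
$$\rho'=-\frac1s,\qquad\Big(\frac{s^p}{p'}\Big)'=\frac{(N-1)s^{p-1}}\rho-f(t),\qquad\rho(t_*)=r_i,\quad s(t_*)=s_i. \tag{6.3}$$
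Here $f$ is only a bounded forcing term. So for small $\tau$ there is a unique Lipschitz solution, and
$$|s-1|\le C\tau,\qquad|\rho(t)-(R-t)|\le C\tau^2 .$$
The formula $\bar u(\rho(t)\theta)=t$ defines a radial solution of $-\Delta_p\bar u=f(\bar u)$, with slope $s$, on the annulus $A=\{r_i<r<\rho(0)\}$. Its boundary slope need not be $1$. Put
$$\beta=\frac{1-s(0)^p}{p'} .$$

On $\{r>r_0,\ 0<U<t_*\}$ write $\xi=\nabla U$, $s=s(U)$, $\rho=\rho(U)$, and
$$m=r-\rho(U),\qquad\text{so that}\qquad m\ge-9\tau,\quad\nabla m=X+\xi/s .$$
Let $\mathcal A$ be the subset where $m<\tau$. Let $\mathcal G\subset\mathcal A$ be the subset where also $|\nabla m|\le\frac12$. On $\mathcal G$ we have $s/2\le|U_r|\le3s/2$. Writing $\iint$ for integration with respect to $dr\,d\theta$, define the excess
$$\mathcal E=\iint_{\mathcal G}\big(|m|+|\nabla m|\big)+\iint_{\mathcal A\setminus\mathcal G}\big(1+|\xi|^p\big).$$

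We also use the coordinates $(\theta,t)\in\mathcal Q=\mathbb S\times(0,t_*)$. Put
$$b(\theta,t)=\min\{r\ge r_0:U(r\theta)\le t\},\qquad\hat m=\min\{b-\rho(t),\tau\}.$$
The map $(r,\theta)\mapsto(\theta,U)$ has Jacobian $|U_r|$. Up to null sets, it is a bijection from $\{0<U<t_*,\ U_r\ne0\}$ onto $\{b>r_0\}$, with inverse $r=b$. By (6.1), $|\{b=r_0\}|\lesssim\delta$.

**Lemma 6.2.** We have
$$\sup_{0<t<t_*}\|\hat m(\cdot,t)\|_{L^1(\mathbb S)}+\|\hat m\|_{L^{N/(N-1)}(\mathcal Q)}\le C\mathcal E+O(\delta). \tag{6.4}$$
Moreover, for every bounded Borel function $\Theta$ on $(0,t_*)$,
$$\Big|\int_{\mathcal G}\Theta(u)\,dx-\int_A\Theta(\bar u)\,dx\Big|\le\big(C\mathcal E+O(\delta)\big)\sup|\Theta|. \tag{6.5}$$

*Proof.* If $U_r$ is bounded away from zero, then $b$ is Lipschitz. The change of variables gives $|D(b-\rho)|\,d\theta\,dt\le C|\nabla m|\,dr\,d\theta$ on $\{b>r_0\}$.

In general, apply this to $U-\epsilon(r-r_0)$, and use lower semicontinuity of the variation on compact subsets of $\mathcal Q$. Since $\nabla m=0$ almost everywhere on $\{m=\tau\}$, we obtain
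$$|D\hat m|(\mathcal Q)\le C\iint_{\mathcal A}|\nabla m|+O(\delta)\le C\mathcal E+O(\delta).$$

By (5.1), (5.2) and (6.1), the point $b(\theta,t_*-)\theta$ lies on $\Sigma_i$ for all $\theta$ outside a set of measure $O(\delta)$. So (5.3) gives $\|\hat m(\cdot,t_*-)\|_{L^1(\mathbb S)}\lesssim\delta$. Integrating in $t$ bounds the first term of (6.4). For the second, extend $\hat m$ by zero and use the Sobolev inequality for $BV$ functions on $\mathbb S\times\mathbb R$ supported in $\mathbb S\times[0,1]$. Its constant does not depend on $\tau$.

For (6.5), let $\mathcal G'\subset\mathcal Q$ be the image of $\mathcal G$. The two integrals equal
$$\int_{\mathcal G'}\Theta(t)\frac{b^{N-1}}{|U_r|}\,d\theta\,dt\qquad\text{and}\qquad\int_{\mathcal Q}\Theta(t)\frac{\rho^{N-1}}s\,d\theta\,dt .$$
On $\mathcal G'$ the weights differ by at most $C(|m|+|\nabla m|)$. The rest of $\mathcal Q$ consists of three sets:

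- the set $\{b=r_0\}$, of measure $O(\delta)$;
- the image of $\mathcal A\setminus\mathcal G$, of measure at most $\mathcal E$;
- the set $\{\hat m=\tau\}$, of measure at most $(t_*/\tau)\sup_t\|\hat m(\cdot,t)\|_{L^1}$.

Since $t_*\le5\tau$, (6.5) follows from (6.4). ∎

**Proposition 6.3.** If $\tau$ is small, then
$$\mathcal E\le C\tau^{1/(2N)}\beta_++O(\delta)\qquad\text{and}\qquad\beta_-\lesssim\delta,$$
where $\beta_\pm=\max\{\pm\beta,0\}$.

*Proof.* Let $\psi\ge0$ be Lipschitz and nonincreasing on $[-9\tau,\infty)$, with $\psi=0$ on $[\tau,\infty)$. Put
$$\eta(t)=\eta_\epsilon(t)\,\eta_\epsilon(t_*-t),\qquad\varphi=\psi(m)\,\eta(U).$$
Apply Lemma 6.1 with $\zeta=r^{1-N}\varphi$. Subtract $\iint\partial_r\big(\varphi\,s(U)^p/p'\big)$, which is a boundary term on $\partial B_{r_0}$. By (6.3), the terms containing $f$ cancel. By (6.1), we obtain
$$\iint J\cdot\nabla\varphi+\mathcal R\,\varphi\le O(\delta)\sup\psi, \tag{6.6}$$
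where
$$J=T(\xi)X-\frac{s^p}{p'}X,\qquad\mathcal R=\frac{|\xi|^p-N|\xi|^{p-2}U_r^2}r+\frac{(N-1)s^{p-1}|U_r|}\rho .$$

The expression $\mathcal R$ vanishes when $r=\rho$ and $\xi=-sX$. So $|\mathcal R|\le C(|m|+|\nabla m|)$ on $\mathcal G$, and $\iint_{\mathcal A}|\mathcal R|\le C\mathcal E$.

Next, $J\cdot\xi=-|U_r|(|\xi|^p-s^p)/p'$. The quantity $\mathcal B=-J\cdot\nabla m$ equals
$$\mathcal B=\Big[\frac{|\xi|^p}p+\frac{s^p}{p'}-s^{p-1}|U_r|\Big]+\frac{|U_r|}s\Big[\frac{|\xi|^p}{p'}+\frac{s^p}p-s|\xi|^{p-2}|U_r|\Big].$$
The second bracket is nonnegative by Young's inequality. The first is $|\xi|^p/p$ minus its tangent plane at $-sX$. Hence
$$\mathcal B\ge c|\nabla m|^2\ \text{ on }\mathcal G,\qquad\mathcal B\ge c(1+|\xi|^p)\ \text{ on }\mathcal A\setminus\mathcal G. \tag{6.7}$$

Now (6.6) becomes
$$\iint|\psi'(m)|\,\eta(U)\,\mathcal B\le\frac1{p'}\iint\psi(m)\,\eta'(U)\,|U_r|\big(|\xi|^p-s^p\big)+\big(C\mathcal E+O(\delta)\big)\sup\psi .$$
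The integral on the right only involves points where $U=u$ and $\xi=\nabla u$. Let $\epsilon\to0$.

In the limit, the part near $U=t_*$ is supported in $\{r\le r_i+\tau\}$, which meets no $\Sigma_j$ with $j\ne i$. By Lemma 5.1, it is $O(\delta)\sup\psi$.

In the part near $U=0$, write $|\xi|^p-s^p=(|\xi|^p-1)+(1-s^p)$. Use (2.2) for the first term. For the second, use the change of variables and (6.1). The result is
$$\iint_{\mathcal A}|\psi'(m)|\,\mathcal B\le\beta\int_{\mathbb S}\psi(\hat m(\theta,0+))\,d\theta+\big(C\mathcal E+O(\delta)\big)\sup\psi. \tag{6.8}$$

Let $\delta_*=O(\delta)$ dominate the $O(\delta)$ terms in (6.4) and (6.8), which do not depend on $\psi$. Put $\Lambda=\mathcal E+\beta_++\delta_*$. Take $\psi(m)$ to be the length of $[m,\tau]\cap[-h,h]$. Then
$$\iint_{\mathcal A\cap\{|m|\le h\}}\mathcal B\le Ch\Lambda\qquad\text{for all }h>0 .$$
We estimate the three parts of $\mathcal E$.

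- Taking $h=9\tau$ and using (6.7) gives $\iint_{\mathcal A\setminus\mathcal G}(1+|\xi|^p)\le C\tau\Lambda$.
- By (6.4), $\iint_{\mathcal G}|m|\le C\tau\Lambda$.
- The set $\mathcal G$ has measure at most $C\tau$. So Lemma 2.2, (6.4) and (6.7) give $\iint_{\mathcal G}|\nabla m|\le C\tau^{1/(2N)}\Lambda$.

Thus $\mathcal E\le C\tau^{1/(2N)}(\mathcal E+\beta_++\delta_*)$. For small $\tau$ this proves the first claim.

If $\beta<0$, the first claim gives $\mathcal E\lesssim\delta$. Take $\psi(m)=(1-m/\tau)_+$ in (6.8). The left side is nonnegative. By (6.4), the integral over $\mathbb S$ equals $|\mathbb S|+O(\delta)$. Hence $-\beta\lesssim\delta$. ∎

## 7. Proofs of the main results

### Proof of Theorem 1

Restore the index $i$ and the original coordinates. Put $B^i=B_{\rho_i(0)}(z_i)$ and $\Omega_*=\{0<u<t_*\}$. For small $\tau$, the radii $\rho_i(0)$ are at least $N/(2M)$.

Up to null sets, the $\mathcal G_i$ are disjoint subsets of $\Omega_*$. Indeed, on $\mathcal G_i$ the angle between $-\nabla u$ and $x-z_i$ is at most $\pi/6$. So at a common point of $\mathcal G_i$ and $\mathcal G_j$ we would have $(x-z_i)\cdot(x-z_j)>0$. For small $\tau$ this contradicts the bounds
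$$|x-z_i|\le R_i+2\tau,\qquad|x-z_j|\le R_j+2\tau,\qquad|z_i-z_j|\ge R_i+R_j-\tau .$$

Consider the Pohozaev field
$$Y=\Big(T(\nabla u)+\big(F(u)-\tfrac1{p'}\big)I\Big)x+\Big(\frac Np-1\Big)u\,\mathbf a(\nabla u).$$
By (2.1), $\operatorname{div}Y=-\Theta(u)$ in $\Omega$, where
$$\Theta(t)=\frac N{p'}-NF(t)+\Big(\frac Np-1\Big)tf(t).$$
For small $\tau$ we have $N/(2p')\le\Theta\le2N/p'$ on $(0,t_*)$.

Integrate this identity over $\Omega_*$, using the cutoff $\eta_\epsilon(u)\eta_\epsilon(t_*-u)$. Integrate the same identity for $\bar u_i$ over $A_i$. The boundary terms compare as follows.

- The flux of $Y$ at level $0$ is $O(\delta)$, by (2.2).
- The outward flux for $\bar u_i$ at level $0$ is $-N\beta_i|B^i|$.
- At level $t_*$, the flux of $Y$ differs from the sum of the radial fluxes by $O(\delta)$. To see this, replace $u$ by $v$ using (5.1) and (5.2). On the radial graph $\Sigma_i$, the flux per unit solid angle is a Lipschitz function of $(|x-z_i|,\nabla v)$, so (5.3) applies.

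Therefore
$$\int_{\Omega_*}\Theta(u)=\sum_i\Big(\int_{A_i}\Theta(\bar u_i)-N\beta_i|B^i|\Big)+O(\delta).$$
Using (6.5) and Proposition 6.3, we obtain
$$\Big|\Omega_*\setminus\bigcup_i\mathcal G_i\Big|+\sum_i(\beta_i)_+\le C\sum_i\mathcal E_i+O(\delta)\le C\tau^{1/(2N)}\sum_i(\beta_i)_++O(\delta).$$
We make the final choice of $\tau$ so that the last sum can be absorbed. Then
$$\Big|\Omega_*\setminus\bigcup_i\mathcal G_i\Big|+\sum_i\big(|\beta_i|+\mathcal E_i\big)\lesssim\delta. \tag{7.1}$$

On each ray from $z_i$, the set $\mathcal G_i$ lies between the radii $r_i+\hat m_i(\theta,t_*-)$ and $\rho_i(0)+\hat m_i(\theta,0+)$. So (6.4) gives $|\mathcal G_i\setminus A_i|\lesssim\delta$. By (6.5) with $\Theta=1$, also $\big||\mathcal G_i|-|A_i|\big|\lesssim\delta$. Together with (7.1), this gives
$$\Big\|\mathbf 1_{\Omega_*}-\sum_i\mathbf 1_{A_i}\Big\|_{L^1}\lesssim\delta .$$
By (5.1) and (5.3),
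$$\Big\|\mathbf 1_{\{u\ge t_*\}}-\sum_i\mathbf 1_{B_{r_i}(z_i)}\Big\|_{L^1}\lesssim\delta .$$
Adding the two estimates gives $\|\mathbf 1_\Omega-\sum_i\mathbf 1_{B^i}\|_{L^1}\lesssim\delta$. This is the statement to which Theorem 1 was reduced in Section 4.

Finally, let $f\equiv1$. Take a cutoff supported in $B_{R_i}(z_i^0)$ and equal to $1$ on the part of this ball where $w\ge2\tau$. Multiply the equation by it and integrate over $\{u>t_*\}$. By (4.2) and (5.1)–(5.3), we get $Ns_i^{p-1}=r_i+O(\delta)$. The quantity $\rho^{N-1}(Ns^{p-1}-\rho)$ is constant along (6.3), and $s(0)=1+O(\delta)$ by (7.1). So $\rho_i(0)=N+O(\delta)$, and each radius can be replaced by $N$. ∎

### Proof of Corollary 2

It suffices to show that $n=1$ in Theorem 1 when $\delta(u)$ is small. Adjusting the radius then at most doubles the error. The volume bound excludes $n=0$.

Suppose that $n\ge2$ along a sequence with $\delta(u_k)\to0$. A subsequence of $\Omega_k$ converges in measure to a union $E$ of finitely many disjoint balls, at least two in number. The Poincaré inequality passes to $E$.

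The balls touch at finitely many points, and points have zero $W^{1,2}$ capacity. So there are Lipschitz functions $g_j$ that converge in $L^2(E)$ to the indicator of one ball, with $\int_E|\nabla g_j|^2\to0$. This contradicts the Poincaré inequality. ∎

### Proof of Theorem 3

Suppose the theorem fails. Then there are solutions $u_k$, on domains with a common $C^{1,\alpha}$ character, and positive numbers $\epsilon_k\to0$, such that $\big||\nabla u_k|-1\big|\le\epsilon_k$ on $\partial\Omega_k$ and always $\rho_+-\rho_->k\epsilon_k$.

By (F1), the $u_k$ are bounded in $C^{1,\alpha'}(\overline{\Omega_k})$. They are admissible with $\delta_k=C\epsilon_k$. Along a subsequence, $\Omega_k$ converges in $C^1$ to a connected $C^1$ domain, which is a ball by Theorem 1. Also $u_k\to w$ in $C^1$ up to the boundary.

Apply Sections 5–7, with $n=1$. For large $k$ we have $U=u$ on $\{r\ge r_0\}$ and $\mathcal G=\Omega_*$. Moreover $\hat m=b-\rho\in C^1(\overline{\mathcal Q})$. By (2.1), the left side of (6.6) now vanishes for every test function $\varphi$ supported in $\Omega_*$. In the variables $(\theta,t)$ this reads
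$$-\operatorname{div}\mathbf A=\frac{\mathcal R}{|u_r|},\qquad\mathbf A=\Big(\frac{|\xi|^{p-2}(\xi-u_rX)}b,\ \frac{|\xi|^p-s^p}{p'}\Big).$$
On $\mathcal G$, the quantities $|D\hat m|$ and $|\nabla m|$ are comparable. Hence
$$|\mathbf A|\le C|D\hat m|,\qquad\mathbf A\cdot D\hat m=\frac{\mathcal B}{|u_r|}\ge c|D\hat m|^2,\qquad|\mathcal R|\le C\big(|\hat m|+|D\hat m|\big).$$
So $\hat m$ solves a linear, uniformly elliptic equation in divergence form with bounded measurable coefficients.

At $t=0$, the last component of $\mathbf A$ is $g(\theta)=\beta+(|\nabla u|^p-1)/p'$. By (7.1), $|g|\lesssim\epsilon_k$. Subtract the divergence-free field $(0,g(\theta))$ from $\mathbf A$, and reflect $\hat m$ evenly across $t=0$. This gives an equation of the same type on $\mathbb S\times(-t_*,t_*)$. Its right side is the divergence of a field of size $O(\epsilon_k)$.

The local boundedness estimate [GT, Theorem 8.17], together with (6.4) and (7.1), gives
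$$\sup_{\mathbb S}|b(\cdot,0)-\rho(0)|\lesssim\|\hat m\|_{L^{N/(N-1)}(\mathcal Q)}+\epsilon_k\lesssim\epsilon_k .$$
Since $\partial\Omega_k$ is the radial graph of $b(\cdot,0)$, this is a contradiction. ∎

## References

[ABR] A. Aftalion, J. Busca, W. Reichel, *Approximate radial symmetry for overdetermined boundary value problems*, Adv. Differential Equations 4 (1999).

[BG] L. Boccardo, T. Gallouët, *Non-linear elliptic and parabolic equations involving measure data*, J. Funct. Anal. 87 (1989).

[BH] F. Brock, A. Henrot, *A symmetry result for an overdetermined elliptic problem using continuous rearrangement and domain derivative*, Rend. Circ. Mat. Palermo 51 (2002).

[BNST] B. Brandolini, C. Nitsch, P. Salani, C. Trombetti, *On the stability of the Serrin problem*, J. Differential Equations 245 (2008).

[Br1] F. Brock, *Continuous rearrangement and symmetry of solutions of elliptic problems*, Proc. Indian Acad. Sci. Math. Sci. 110 (2000).

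[Br2] F. Brock, *Symmetry for a general class of overdetermined elliptic problems*, arXiv:1512.05126.

[CHVY] J. A. Carrillo, S. Hittmeir, B. Volzone, Y. Yao, *Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics*, Invent. Math. 218 (2019).

[CM] A. Cianchi, V. Maz'ya, *Second-order two-sided estimates in nonlinear elliptic problems*, Arch. Ration. Mech. Anal. 229 (2018).

[CMV] G. Ciraolo, R. Magnanini, V. Vespri, *Hölder stability for Serrin's overdetermined problem*, Ann. Mat. Pura Appl. 195 (2016).

[CWZ] D. Cao, J. Wei, W. Zhan, *Symmetry in Serrin-type overdetermined problems*, arXiv:2506.02423.

[Di] E. DiBenedetto, *$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations*, Nonlinear Anal. 7 (1983).

[EG] L. C. Evans, R. F. Gariepy, *Measure Theory and Fine Properties of Functions*, CRC Press, 1992.

[Fe] W. M. Feldman, *Stability of Serrin's problem and dynamic stability of a model for contact angle motion*, SIAM J. Math. Anal. 50 (2018).

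[FZ] A. Figalli, Y. R.-Y. Zhang, *Serrin's overdetermined problem in rough domains*, J. Eur. Math. Soc. (2025).

[GL] N. Garofalo, J. L. Lewis, *A symmetry result related to some overdetermined boundary value problems*, Amer. J. Math. 111 (1989).

[GO] A. Gilsbach, M. Onodera, *Linear stability estimates for Serrin's problem via a modified implicit function theorem*, arXiv:2103.07072.

[GT] D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

[Li] G. M. Lieberman, *Boundary regularity for solutions of degenerate elliptic equations*, Nonlinear Anal. 12 (1988).

[MP] R. Magnanini, G. Poggesi, *Nearly optimal stability for Serrin's problem and the Soap Bubble theorem*, Calc. Var. Partial Differential Equations 59 (2020).

[Se] J. Serrin, *A symmetry problem in potential theory*, Arch. Ration. Mech. Anal. 43 (1971).

[To] P. Tolksdorf, *Regularity for a more general class of quasilinear elliptic equations*, J. Differential Equations 51 (1984).

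[We] H. F. Weinberger, *Remark on the preceding paper of Serrin*, Arch. Ration. Mech. Anal. 43 (1971).

[X0] *Symmetry and linear stability in Serrin's overdetermined problem via the stability of the parallel surface problem*, arXiv:1501.07531.

[X1] *Asymptotic behavior of solutions to the critical $p$-Laplace equation near isolated singularities*, arXiv:2611.09440.

[X2] *Stability for overdetermined anisotropic $p$-Laplacian problems*, arXiv:2612.14529.

[ZZ] Y. Zhang, W. Zou, *Stability of Serrin-type overdetermined problems for the $p$-Laplacian and related operators*, arXiv:2610.27953.
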